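\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\re}{\mathfrak{Re}\,}
\newcommand{\fbl}{\mathrm{FBL}}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}

\title{Lattice automorphisms without invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The invariant subspace problem for lattice homomorphisms is solved in the negative. A lattice automorphism $T$ of a separable complex AM-space is constructed so that no power $T^m$, $m\neq0$, has a non-trivial closed invariant subspace. The operator is induced by the bilateral shift on a suitably normed free complex lattice. Its spectrum is the unit circle, and the norms of its powers can be kept below any prescribed quasianalytic weight. As a consequence, Wermer's growth condition is shown to be the exact threshold for the existence of invariant subspaces of lattice automorphisms.
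\end{abstract}

\maketitle

\section{Introduction}

Lattice homomorphisms are among the most rigid operators on a Banach lattice: on the usual function spaces they are weighted composition operators, and one may hope that this structure always produces invariant subspaces. Operators without non-trivial closed invariant subspaces were first constructed by P. Enflo \cite{Enflo} and C. J. Read \cite{Read}, and very recently also on Hilbert space \cite{Hilbert} and on reflexive $L_p$-spaces \cite{Lp}. For positive operators, the existence of invariant subspaces was conjectured by Y. A. Abramovich, C. D. Aliprantis and O. Burkinshaw (see \cite{AAB} and \cite[Chapter 10]{AA}), and lattice homomorphisms are singled out in \cite{GGT} as the first class in which the question should be understood. This is the \emph{invariant subspace problem for lattice homomorphisms}: does every lattice homomorphism on a complex Banach lattice of dimension greater than one have a non-trivial closed invariant subspace?

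The previous results that we know of are all affirmative. On $C(K)$-spaces this follows from M. G. Krein's theorem that the adjoint of a positive operator has an eigenvector (see \cite{AAB}). E. A. Gallardo-Guti\'errez, J. Gonz\'alez-Do\~na and P. Tradacete settled the case of lattices ordered by an unconditional basis \cite{GGT}. In particular, no counterexample on $\ell_p$ or $c_0$ can be a lattice homomorphism. A. K. Kitover and A. W. Wickstead found lattice homomorphisms without invariant closed \emph{sublattices} \cite{KW}, among them some Bishop operators. However, all Bishop operators are now known to have hyperinvariant subspaces \cite{GM,Tcaciuc}, as do the ergodic weighted translations on $L_p$ whose weight has an integrable logarithm \cite{Tcaciuc}. Finally, on an arbitrary Banach lattice, a theorem of J. Wermer \cite{Wermer} covers the lattice automorphisms such that
\begin{equation}\label{eq:wermer}
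\sum_{k\in\Z}\frac{\log^+\|T^k\|}{1+k^2}<\infty .
\end{equation}

We show that the answer is nevertheless negative, as soon as one allows any growth beyond \eqref{eq:wermer}. Let $\omega\geq 1$ be a submultiplicative function on $\Z$ which tends to infinity, with $\omega(0)=1$ and $\sum_k\log\omega(k)/(1+k^2)=\infty$. We construct a complex AM-space $X$, linearly isomorphic to $C[0,1]$, and a lattice automorphism $T:X\to X$ such that:
\begin{enumerate}
\item no power $T^m$, $m\in\Z\setminus\{0\}$, has a non-trivial closed invariant subspace,
\item $\|T^k\|\leq\omega(k)$ for every $k\in\Z$,
\item the spectrum of $T$ is the unit circle.
\end{enumerate}
For instance, both $T$ and $T^{-1}$ can have norm at most $1+\varepsilon$.

Our starting point is the construction of the free complex Banach lattice $\fbl_\C[E]$ by D. de Hevia and P. Tradacete \cite{HT}, which builds on the real case \cite{ART}. Their idea is to keep a fixed lattice of positively homogeneous functions on $E^*$, on which every operator of $E$ acts as a lattice homomorphism by composition, and to obtain the desired property by restricting the functionals that are allowed in the computation of the norm. We apply this to the bilateral shift, and restrict the functionals infinitely many times. The induced operator remains a lattice automorphism throughout. Each restriction forces a relation $\|Uq-v\|\leq 1/2$, where $U$ is a polynomial in $T$ or $T^{-1}$ and $q,v$ are given elements of the lattice.

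The general scheme of imposing such relations is due to Enflo \cite{Enflo} (see also \cite{Beauzamy}). From his work we take the requirement that the bound for $\|U\|$ be uniform as $q$ runs over a ball, the use of lacunary powers as independent variables, and the role of concentration at low degrees. His estimates for products of polynomials do not apply here, because $q$ is a non-linear function. We replace them with a convexity argument and a gap theorem of L. de Branges. Moreover, we let the target $v$ vary and keep the accuracy $1/2$ fixed. This is enough by Riesz's lemma, and it allows us to disregard infinitely many relations at the cost of a bounded factor.

After fixing the notation in Section \ref{s:prelim}, we prove in Section \ref{s:corr} the uniform lower estimate on which everything rests (Proposition \ref{p:graded}). Section \ref{s:renorm} introduces the seminorms on the free lattice and describes the effect of adding one relation. The induction is carried out in Section \ref{s:construction}, which ends with the main result, Theorem \ref{t:main}. Section \ref{s:spectrum} is devoted to the spectrum of $T$ and to the optimality of the growth condition (Corollary \ref{c:sharp}).

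\section{Preliminaries}\label{s:prelim}

We refer to \cite{AA,Schaefer} for real and complex Banach lattices. A \emph{lattice automorphism} is a bijective operator $T:X\to X$ with $|Tf|=T|f|$ for all $f\in X$. A closed subspace of a complex $C(K)$-space which is stable under conjugation and modulus is a complex \emph{AM-space}. An operator is called \emph{transitive} if it has no non-trivial closed invariant subspace.

The elements of $\fbl_\C[E]$ can be regarded as positively homogeneous functions on $E^*$, and the lattice homomorphism induced by an operator on $E$ is the composition with its adjoint \cite[Sections 3 and 4]{HT}. We only need the following concrete instance. Give $\C^\Z$ the product topology, let $c_{00}$ be the subspace of finitely supported sequences, and let $(Sx)(k)=x(k+1)$. Denote by $\cL$ the complex vector lattice of all continuous functions $f:\C^\Z\to\C$ which depend on finitely many coordinates and satisfy $f(tx)=tf(x)$ for $t\geq0$. Thus $\cL$ is the union of the free complex Banach lattices over the finite-dimensional coordinate subspaces of $\ell_1(\Z)$. The bilateral shift induces the lattice automorphism
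$$
T:\cL\to\cL,\qquad Tf=f\circ S.
$$
For every $f\in\cL$ there is $a\in\N$ such that $f(x)$ depends only on $(x(k))_{|k|\leq a}$ and
\begin{equation}\label{eq:window}
|f(x)|\leq a\max_{|k|\leq a}|x(k)|,\qquad x\in\C^\Z.
\end{equation}

By a \emph{weight} we always mean a function $w:\Z\to[1,\infty)$ such that $w(0)=1$, $w(k+h)\leq w(k)w(h)$ for all $k,h$, and $w(k)\to\infty$ as $|k|\to\infty$. A weight is \emph{quasianalytic} if
$$
\sum_{k\in\Z}\frac{\log w(k)}{1+k^2}=\infty .
$$
No symmetry or monotonicity is assumed. Quasianalyticity will be used only through the following result \cite[Theorem 63]{dB} (see also \cite{Poltoratski}).

\begin{thm}[de Branges]\label{t:gap}
Let $G:\mathbb R\to[1,\infty)$ be such that $\log G$ is uniformly continuous and $\int_{\mathbb R}\log G(t)\,(1+t^2)^{-1}dt=\infty$. If $\mu$ is a complex measure on $\mathbb R$ with $\int G\,d|\mu|<\infty$ whose Fourier transform vanishes on an interval, then $\mu=0$.
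\end{thm}

Finally, $\N_0=\N\cup\{0\}$. Multi-indices $\gamma\in\N_0^M$ are ordered coordinatewise, $|\gamma|$ is the sum of the entries of $\gamma$, and $e_1,\dots,e_M$ are the unit multi-indices.

\section{Correlations and quasianalytic weights}\label{s:corr}

Throughout this section $w$ is a quasianalytic weight. For $r\in\ell_1(\Z)$, $\psi\in\ell_\infty(\Z)$ and $l\in\Z$ we write
$$
[r,\psi]_l=\sum_{k\in\Z}r(k)\psi(k+l).
$$

\begin{lem}\label{l:nonzero}
If $r\neq0$, $\psi\neq0$ and $\sup_k|\psi(k)|w(-k)<\infty$, then $[r,\psi]_l\neq0$ for some $l\in\Z$.
\end{lem}

\begin{proof}
Put $\hat a(\theta)=\sum_ka(k)e^{ik\theta}$ for $a\in\ell_1(\Z)$. The set $\mathcal J$ of those $a$ with $[a,\psi]_l=0$ for all $l$ is an ideal of the convolution algebra $\ell_1(\Z)$. Suppose that $r\in\mathcal J$, and take a small arc $\Delta=[\theta_0-2\delta,\theta_0+2\delta]$ on which $\hat r$ has no zeros. If $\chi\geq0$ is a smooth function on the circle vanishing exactly on $\Delta$, then by Wiener's lemma $|\hat r|^2/(|\hat r|^2+\chi)$ is the transform of an element of $\mathcal J$. This function equals $1$ on $\Delta$, so $\mathcal J$ contains every $a\in\ell_1(\Z)$ such that $\hat a$ is supported in $\Delta$.

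Choose $a$ with $\hat a$ smooth, supported in $[-\delta,\delta]$, and $a(0)\neq0$. For $|\theta-\theta_0|\leq\delta$ the sequence $(a(k)e^{-ik\theta})_k$ belongs to $\mathcal J$. Hence, for each $l$, the Fourier transform of the measure $\mu$ with mass $a(k)\psi(k+l)$ at $k\in\Z$ vanishes on an interval. Let $\log G$ be the piecewise affine interpolation of $\log w(-k)$. It is Lipschitz because $w$ is submultiplicative, and $\int G\,d|\mu|<\infty$ because $w(-k)\leq w(l)w(-k-l)$. Theorem \ref{t:gap} gives $\mu=0$. Thus $\psi(l)=0$ for every $l$, a contradiction.
\end{proof}

For $b\geq2$, consider the convex set
$$
\mathcal H_b=\bigl\{\psi:\ \re\psi(0)\geq1/2,\ \ |\psi(k)|\leq b/w(-k)\text{ for all }k\in\Z\bigr\},
$$
which is norm compact in $c_0(\Z)$.

\begin{lem}\label{l:uniform}
Given $b\geq2$ and $\sigma\in(0,1]$, there are $\kappa>0$ and $L\in\N$ with the following property. If $(r_\alpha)$ is a finite family in $\ell_1(\Z)$ with
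$$
\sum_{\alpha,k}|r_\alpha(k)|w(k)^2\leq1\qquad\text{and}\qquad\sum_\alpha\|r_\alpha\|_1\geq\sigma,
$$
then there is a non-empty set $A$ of indices such that, for every choice of $\psi_\alpha\in\mathcal H_b$,
$$
\max_{|l|\leq L}\Bigl|\sum_{\alpha\in A}[r_\alpha,\psi_\alpha]_l\Bigr|\geq\kappa .
$$
\end{lem}

\begin{proof}
The set $\mathcal R=\{r:\|r\|_1=1,\ \sum_k|r(k)|w(k)^2\leq2/\sigma\}$ is compact in $\ell_1(\Z)$. By Lemma \ref{l:nonzero} and compactness, there are $L\in\N$ and $\delta>0$ such that $\max_{|l|\leq L}|[r,\psi]_l|\geq2\delta$ on $\mathcal R\times\mathcal H_b$. Cover $\mathcal R$ by $J$ balls of radius $\delta/b$ with centers in $\mathcal R$.

The non-zero $r_\alpha$ with $r_\alpha/\|r_\alpha\|_1\notin\mathcal R$ contribute at most $\sigma/2$ to $\sum_\alpha\|r_\alpha\|_1$. Hence there are a center $r$ and a set $A$ such that $r_\alpha/\|r_\alpha\|_1$ lies within $\delta/b$ of $r$ for all $\alpha\in A$, and $s=\sum_{\alpha\in A}\|r_\alpha\|_1\geq\sigma/(2J)$. By convexity, $\psi=s^{-1}\sum_{\alpha\in A}\|r_\alpha\|_1\psi_\alpha$ belongs to $\mathcal H_b$, and for every $l$
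$$
\Bigl|\sum_{\alpha\in A}[r_\alpha,\psi_\alpha]_l-s[r,\psi]_l\Bigr|\leq s\delta .
$$
So we can take $\kappa=\delta\sigma/(2J)$.
\end{proof}

We need a graded version of this lemma. The essential point is that its constants do not depend on the index set. Given sets $I_0,I_1,\dots$, we write $I_{<d}=\bigcup_{e<d}I_e$ and $I_{\leq d}=\bigcup_{e\leq d}I_e$.

\begin{prop}\label{p:graded}
Given $w$, $D\in\N_0$, $b\geq2$ and $\sigma\in(0,1]$, there are $\tau,\kappa\in(0,1]$ and $L\in\N$ with the following property. Let $I$ be a countable set, let $I_0,\dots,I_D$ be disjoint finite subsets of $I$, and let $\Omega(\alpha,k)=\rho(\alpha)^2w(k)^2$ for some $\rho:I\to[1,\infty)$. Suppose that for every $d\leq D$ and every non-empty $A\subset I_d$ we have a function $g_A:I\times\Z\to\C$ such that
\begin{enumerate}
\item $|g_A(\alpha,0)-1|\leq1/2$ and $|g_A(\alpha,k)|\leq\max\{\tau\Omega(\alpha,k),b/w(-k)\}$ if $\alpha\in A$,
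\item $|g_A(\alpha,k)|\leq\max\{\tau\Omega(\alpha,k),b\}$ if $\alpha\in I_{<d}$,
\item $|g_A(\alpha,k)|\leq\tau\Omega(\alpha,k)$ for all other $\alpha$.
\end{enumerate}
If $r:I\times\Z\to\C$ satisfies $\sum_{I\times\Z}|r|\,\Omega\leq1$ and $\sum_{I_{\leq D}\times\Z}|r|\geq\sigma$, then for some $A$ and some $|l|\leq L$
$$
\Bigl|\sum_{\alpha,k}r(\alpha,k)\,g_A(\alpha,k+l)\Bigr|\geq\kappa .
$$
\end{prop}

\begin{proof}
Put $\sigma_D=\sigma/(D+1)$. Once $\sigma_d$ is defined, let $\kappa_d,L_d$ be given by Lemma \ref{l:uniform} for $b$ and $\sigma_d$, and put $\sigma_{d-1}=\min\{\sigma_d,\kappa_d/(4b(D+1))\}$. Set
$$
L=\max_{0\leq d\leq D}L_d,\qquad\kappa=\tfrac12\min\{1,\kappa_0,\dots,\kappa_D\},\qquad\tau=\frac{\kappa}{2\max_{|l|\leq L}w(l)^2}.
$$
Write $r_\alpha=r(\alpha,\cdot)$. Since $\sigma_0+\dots+\sigma_D\leq\sigma$, there is a least $d$ with $\sum_{\alpha\in I_d}\|r_\alpha\|_1\geq\sigma_d$. By minimality,
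$$
\sum_{\alpha\in I_{<d}}\|r_\alpha\|_1\leq\frac{\kappa_d}{4b}.
$$
Let $A\subset I_d$ be the set provided by Lemma \ref{l:uniform} for $(r_\alpha)_{\alpha\in I_d}$. For $\alpha\in A$, put $\psi_\alpha(k)=g_A(\alpha,k)$ if $|g_A(\alpha,k)|\leq b/w(-k)$, and $\psi_\alpha(k)=0$ otherwise. The first alternative holds for $k=0$, so $\psi_\alpha\in\mathcal H_b$. Put $\psi_\alpha=0$ for $\alpha\notin A$. Then, for all $\alpha$ and $k$,
$$
|g_A(\alpha,k)-\psi_\alpha(k)|\leq\tau\Omega(\alpha,k)+b\,\mathbf 1_{I_{<d}}(\alpha).
$$
Take $|l|\leq L_d$ with $|\sum_{\alpha\in A}[r_\alpha,\psi_\alpha]_l|\geq\kappa_d$. As $\Omega(\alpha,k+l)\leq w(l)^2\Omega(\alpha,k)$, the sum in the statement has modulus at least $\kappa_d-\tau w(l)^2-\kappa_d/4\geq\kappa_d/2\geq\kappa$.
\end{proof}

\section{Seminorms on the free lattice}\label{s:renorm}

\begin{defn}
Let $w$ be a quasianalytic weight and $0\leq u\in\cL$. The \textbf{gauge} given by $(w,u)$ is the function
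$$
p(x)=\sup_{k\in\Z}\max\Bigl\{\frac{|x(k)|}{w(k)},\frac{u(S^kx)}{w(k)^2}\Bigr\}\in[0,\infty],\qquad x\in\C^\Z.
$$
We put $K_p=\{x:p(x)\leq1\}$ and $\|f\|_p=\sup_{x\in K_p}|f(x)|$ for $f\in\cL$.
\end{defn}

The set $K_p$ is compact and $\|\cdot\|_p$ is a lattice seminorm. When $u=0$, $K_p$ is the dual unit ball of the weighted space $\ell_1(\Z,w)$, and $\|\cdot\|_p$ is the norm of the lattice $\fbl_\C^{(\infty)}[\ell_1(\Z,w)]$ from \cite[Section 3]{HT}. The role of $u$ is to discard some of the functionals. The gauge $p$ is positively homogeneous, and $0<p(x)<\infty$ for $0\neq x\in c_{00}$. We will constantly use that
\begin{equation}\label{eq:shift}
p(S^kx)\leq w(k)^2p(x),\qquad\|T^kf\|_p\leq w(k)^2\|f\|_p,
\end{equation}
and that $|f(x)|\leq\|f\|_p\,p(x)$ for $x\in c_{00}$.

\begin{lem}\label{l:basic}
Let $p$ be the gauge given by $(w,u)$.
\begin{enumerate}
\item For every $f\in\cL$ there is $z\in K_p\cap c_{00}$ with $|f(z)|=\|f\|_p$.
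\item If $z\in K_p\cap c_{00}$, then $z+\mathbf 1_{\{l\}}\in K_p$ for all large $l$.
\item If $z\in c_{00}$, then $\sup_kw(-k)\,p(S^kz)<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a$ be as in \eqref{eq:window} for $u$.

(1) Let $|f|$ attain its maximum over $K_p$ at $x$, and let $z=x\mathbf 1_{[-l,l]}$. If $|k|\leq l-a$, then $u(S^kz)=u(S^kx)\leq w(k)^2$. For the remaining $k$ we have $u(S^kz)\leq a\,w(k)\max_{|h|\leq a}w(h)$, which is at most $w(k)^2$ if $l$ is large. Thus $z\in K_p$ and $f(z)=f(x)$ for large $l$.

(2) For large $l$ we have $z(l)=0$. Adding $\mathbf 1_{\{l\}}$ changes $u(S^kz)$ only when $|k-l|\leq a$, and for large $l$ the new value is at most $a\leq w(k)^2$.

(3) Only finitely many $h$ satisfy $z(h)\neq0$ or $u(S^hz)\neq0$, and for each of them $1/w(h-k)\leq w(-h)/w(-k)$.
\end{proof}

We now describe how a relation is imposed. Fix a gauge $p$ given by $(w,u)$, functions $q,v\in\cL$, a vector $c\in\C^M$, a number $W\geq2$ and an integer $m\neq0$. For $t\in\N$, let
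$$
N=(N_1,\dots,N_M)=(mt,mt^2,\dots,mt^M),
$$
and define
\begin{align*}
w'(k)&=\min\bigl\{W^{|\gamma|}w(h):\ \gamma\in\N_0^M,\ h\in\Z,\ \gamma\cdot N+h=k\bigr\},\\
u'&=u\vee2\Bigl|\sum_{\nu=1}^Mc_\nu T^{N_\nu}q-v\Bigr|.
\end{align*}
It is immediate that $w'$ is a weight. It is quasianalytic, because $w'\geq w^\theta$ whenever $\theta\in(0,1]$ is so small that $w(N_\nu)^\theta\leq W$ for all $\nu$. The gauge $p'$ given by $(w',u')$ will be called the \emph{refinement} of $p$ with data $(q,v,c,W,m,t)$. We have $w'\leq w$, $p'\geq p$, and
\begin{equation}\label{eq:relation}
w'(N_\nu)\leq W\quad(1\leq\nu\leq M),\qquad\Bigl\|\sum_\nu c_\nu T^{N_\nu}q-v\Bigr\|_{p'}\leq\frac12 .
\end{equation}

The next lemma estimates $p'$ on sequences obtained by gluing. All the data except $t$ are kept fixed.

\begin{lem}\label{l:glue}
Let $(x_\gamma)_{\gamma\in\N_0^M}$ be a family in $c_{00}$ with finitely many non-zero members, and put
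$$
x^t=\sum_\gamma S^{-\gamma\cdot N}x_\gamma,\qquad R_\gamma(k)=2\Bigl|\sum_\nu c_\nu q(S^kx_{\gamma+e_\nu})-v(S^kx_\gamma)\Bigr|.
$$
Let $f\in\cL$ and $\varepsilon>0$.
\begin{enumerate}
\item For each fixed $(\gamma,k)$, we have $f(S^{\gamma\cdot N+k}x^t)=f(S^kx_\gamma)$ if $t$ is large.
\item If $t$ is large, then for all $(\gamma,k)$
$$
|f(S^{\gamma\cdot N+k}x^t)|\leq\max\bigl\{\varepsilon W^{2|\gamma|}w(k)^2,\ |f(S^kx_\gamma)|\bigr\}.
$$
\item If $t$ is large, then for all $(\gamma,k)$
$$
p'(S^{\gamma\cdot N+k}x^t)\leq\max\Bigl\{\varepsilon W^{2|\gamma|}w(k)^2,\ \sup_{\beta\geq\gamma}p(S^kx_\beta),\ \sup_{\beta\geq\gamma,\,h\in\Z}\frac{R_\beta(k+h)}{w(h)^2}\Bigr\}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
If $\beta\neq\gamma$, then $|(\gamma-\beta)\cdot N|\to\infty$ as $t\to\infty$. Hence $S^{\gamma\cdot N+k}x^t$ eventually agrees with $S^kx_\gamma$ on any given finite set, which proves (1).

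Since $\|x^t\|_\infty\leq\sum_\gamma\|x_\gamma\|_\infty$, inequality \eqref{eq:window} for $f,u,q,v$ yields a constant $b$ which bounds $|x^t(l)|$, $|f(S^lx^t)|$ and $u'(S^lx^t)$ for all $l$ and all $t$. Only finitely many $(\gamma,k)$ satisfy $\varepsilon W^{2|\gamma|}w(k)^2<b$, so (2) follows from (1).

By the definition of $w'$, the left-hand side in (3) is the supremum over $\beta\geq\gamma$ and $h\in\Z$ of
$$
\max\Bigl\{\frac{|x^t(\beta\cdot N+k+h)|}{W^{|\beta-\gamma|}w(h)},\ \frac{u'(S^{\beta\cdot N+k+h}x^t)}{W^{2|\beta-\gamma|}w(h)^2}\Bigr\}.
$$
This number is at most $b/(W^{|\beta-\gamma|}w(h))$. It is therefore at most $\varepsilon W^{2|\gamma|}w(k)^2$, except for a finite set of quadruples $(\gamma,k,\beta,h)$ which does not depend on $t$. For these quadruples and large $t$, (1) shows that the two numerators are $|x_\beta(k+h)|$ and $\max\{u(S^{k+h}x_\beta),R_\beta(k+h)\}$. This gives (3).
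\end{proof}

Thus a given sequence $x_0$ can be made to satisfy the new relation, provided that we find small sequences $x_{e_\nu}$ which make $R_0$ small. This suggests the following notion.

\begin{defn}
Let $p$ be a gauge with weight $w$. We say that $q$ \textbf{divides} $v$ with constants $(C,\eta)$ for $p$ if, for every finite set $F\subset c_{00}$, there are $M\in\N$ and $c\in\C^M$ with $\sum_\nu|c_\nu|\leq C$ such that every $x\in F$ admits $y_1,\dots,y_M\in c_{00}$ with
\begin{equation}\label{eq:divides}
p(y_\nu)\leq\eta\,p(x),\qquad\Bigl|\sum_\nu c_\nu q(S^ky_\nu)-v(S^kx)\Bigr|\leq\eta\,p(x)\,w(k)^2\quad(k\in\Z).
\end{equation}
\end{defn}

\begin{lem}\label{l:HB}
Let $\|v\|_p\leq1$ and $\eta,\delta>0$. Suppose that, whenever $r:\Z\to\C$ satisfies
\begin{equation}\label{eq:r}
\sum_k|r(k)|w(k)^2\leq1\quad\text{and}\quad\Bigl|\sum_kr(k)v(S^kx)\Bigr|\geq\eta\ \text{ for some }x\in K_p,
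\end{equation}
there is $y\in K_p\cap c_{00}$ with $|\sum_kr(k)q(S^ky)|\geq\delta$. Then $q$ divides $v$ with constants $(4/(\delta\eta),\eta)$ for $p$.
\end{lem}

\begin{proof}
Equip $c_{00}$ with the norm $\sup_k|a(k)|/w(k)^2$. For $y\in c_{00}$ let $\mathbf q(y)=(q(S^ky))_k\in c_{00}$, and let $\mathcal C$ be the absolutely convex hull of $\mathbf q(K_p\cap c_{00})$. Given $x\in K_p\cap c_{00}$, the sequence $a=(v(S^kx))_k$ has norm at most $1$ by \eqref{eq:shift}. If its distance to $\delta^{-1}\mathcal C$ were at least $\eta$, the Hahn--Banach theorem would give $r$ with $\sum_k|r(k)|w(k)^2=1$ and
$$
1\geq|\langle r,a\rangle|\geq\eta+\delta^{-1}\sup_{a'\in\mathcal C}|\langle r,a'\rangle| .
$$
Then \eqref{eq:r} holds, so the right-hand side is at least $\eta+1$, which is absurd.

Hence $a$ is within $\eta$ of an element of $\delta^{-1}\mathcal C$. Splitting the real and imaginary parts of the coefficients into their positive and negative parts, and using $\mathbf q(0)=0$, we can write this element as
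$$
\delta^{-1}\sum_{\zeta^4=1}\zeta\int\mathbf q\,d\mu_\zeta^x,
$$
where the $\mu_\zeta^x$ are finitely supported probability measures on $K_p\cap c_{00}$.

It remains to make the coefficients independent of $x\in F$. We may assume that $0\notin F$. Let $\mu_\zeta$ be the product of the measures $\mu_\zeta^{x/p(x)}$, $x\in F$. Let $\nu$ run over the pairs $(\zeta,\mathbf y)$, where $\mathbf y=(\mathbf y_x)_{x\in F}$ is an atom of $\mu_\zeta$. Put $c_\nu=\zeta\mu_\zeta(\{\mathbf y\})/(\delta\eta)$ and, for a given $x\in F$, put $y_\nu=\eta\,p(x)\,\mathbf y_x$. Then $\sum_\nu|c_\nu|=4/(\delta\eta)$, and \eqref{eq:divides} follows from the positive homogeneity of $q$ and $v$.
\end{proof}

\section{Construction of the automorphism}\label{s:construction}

Fix a quasianalytic weight $\omega$, and let $p_0$ be the gauge given by $(\omega^{1/2},0)$. We are going to construct successive refinements $p_1,p_2,\dots$, and we write $w_j$, $K_j$, $\|\cdot\|_j$ for the weight, the compact set and the seminorm of $p_j$. Let $\mathcal D\subset\cL$ be a countable $\|\cdot\|_0$-dense set, which exists because $K_0$ is compact and metrizable. Fix
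\begin{itemize}
\item a sequence $(q_n',v_n')_{n\geq1}$ in $\mathcal D\times\mathcal D$ in which every pair occurs infinitely often,
\item a sequence $(n(j),f_j,m_j)_{j\geq1}$ in $\N\times\mathcal D\times(\Z\setminus\{0\})$, with $n(j)\leq j$, in which every triple occurs infinitely often.
\end{itemize}
We call $n(j)$ the \emph{type} of step $j$. To prevent the space from collapsing, we also construct integers $k_1,k_2,\dots$ and finite sets $\Xi_j\subset K_j\cap c_{00}$ such that
\begin{equation}\label{eq:Xi}
\bigl\{(\xi(0),\xi(k_1),\dots,\xi(k_j)):\xi\in\Xi_j\bigr\}=\{1\}\times\{0,1\}^j,
\end{equation}
starting with $\Xi_0=\{\mathbf 1_{\{0\}}\}$.

As soon as $p_{n-1}$ and $\Xi_{n-1}$ are available, we fix the data of type $n$, in the following order.
\begin{enumerate}
\item[(a)] Put $(q_n,v_n)=(q_n',v_n')$ if $\|q_n'\|_{n-1}\geq1$ and $\|v_n'\|_{n-1}\leq1$. Otherwise put $q_n(x)=x(0)$ and $v_n=0$. In both cases $\|q_n\|_{n-1}\geq1\geq\|v_n\|_{n-1}$. Let
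$$
V_n=|v_1|\vee\dots\vee|v_n|,\qquad Q_n=1+\|q_n\|_0 .
$$
Note that $\|V_n\|_{n-1}\leq1$.
\item[(b)] By Lemma \ref{l:basic}, choose $z_n\in K_{n-1}\cap c_{00}$ with $|q_n(z_n)|=1$, and $\Phi_n\geq1$ such that
$$
\varphi_n(k):=p_{n-1}(S^kz_n)\leq\Phi_n/w_{n-1}(-k),\qquad k\in\Z.
$$
\item[(c)] Using the constants of the previous types, put
$$
\eta_n=\min\Bigl(\bigl\{\tfrac12\bigr\}\cup\Bigl\{\frac{\tau_i}{2E_i}:i<n\Bigr\}\Bigr),\qquad B_n=\max\bigl(\{1\}\cup\{4C_iQ_i:i<n\}\bigr).
$$
\item[(d)] By \eqref{eq:window}, choose $\Lambda_n\geq2$ such that $|v_n(S^kx)|\leq\frac12\eta_n\Lambda_nw(k)$ for all $k$, whenever $w\leq w_0$ is a weight and $|x|\leq w$. Put
$$
D_n=\lfloor\log_2\Lambda_n\rfloor,\qquad W_n=1+\max_{i\leq n}\Lambda_i,\qquad E_n=4B_n^{D_n}\Phi_n .
$$
\item[(e)] Let $\tau,\kappa,L$ be given by Proposition \ref{p:graded} for $w=w_{n-1}$, $D=D_n$, $b=Q_nE_n$ and $\sigma=\Lambda_n^{-2}$. Put
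$$
\tau_n=\frac{\tau}{4Q_nB_n^{D_n}W_n^{2D_n}},\qquad\delta_n=\frac{\kappa}{E_n\max_{|l|\leq L}\omega(l)},\qquad C_n=\frac4{\delta_n\eta_n}.
$$
\end{enumerate}

Step $j$ consists in fixing the data of type $j$ and then defining $p_j$ as the refinement of $p_{j-1}$ with data
\begin{equation}\label{eq:step}
(q,v_s,c,W_s,m_j,t),\quad\text{where }s=n(j),\quad q=\begin{cases}f_j&\text{if }\|f_j-q_s\|_{j-1}\leq1/8,\\ q_s&\text{otherwise.}\end{cases}
\end{equation}
The vector $c\in\C^{M_j}$ and the integer $t$ will be chosen in Lemma \ref{l:step}. We denote by $N^{(j)}\in\Z^{M_j}$ the resulting vector of exponents. The whole difficulty is to have $\sum_\nu|c_\nu|\leq C_s$ at each of the infinitely many steps of type $s$. For this purpose we carry along a supply of test sequences.

For $j\geq n-1$, let $I^{n,j}=\prod_{i=n}^j\N_0^{M_i}$, with $I^{n,n-1}=\{0\}$. For $\alpha=(\gamma_n,\dots,\gamma_j)\in I^{n,j}$ and $k\in\Z$, put
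$$
N(\alpha)=\sum_{i=n}^j\gamma_i\cdot N^{(i)},\qquad\rho(\alpha)=\prod_{i=n}^jW_{n(i)}^{|\gamma_i|},\qquad\Omega(\alpha,k)=\rho(\alpha)^2w_{n-1}(k)^2 .
$$
The function $\Omega$ is submultiplicative on $I^{n,j}\times\Z$, and the definition of a refinement gives
\begin{equation}\label{eq:wj}
w_j(h)^2=\min\{\Omega(\alpha,k):\ \alpha\in I^{n,j},\ k\in\Z,\ N(\alpha)+k=h\}.
\end{equation}
We grade those multi-indices which involve only steps of type less than $n$, by means of the finite sets
$$
I^{n,j}_d=\Bigl\{\alpha\in I^{n,j}:\ \sum_i|\gamma_i|=d,\ \text{ and }\gamma_i=0\text{ whenever }n(i)\geq n\Bigr\}.
$$
For a non-empty set $A\subset I_d^{n,j}$, put
$$
P_A(\alpha,k)=\begin{cases}\varphi_n(k)&\text{if }\alpha\in A,\\ B_n^d\Phi_n&\text{if }\alpha\in I^{n,j}_{<d},\\ 0&\text{otherwise.}\end{cases}
$$

\begin{defn}
We say that $p_j$ \textbf{admits tests of type} $n$ if, for every $d\leq D_n$ and every non-empty $A\subset I_d^{n,j}$, there is $x_A\in c_{00}$ such that for all $\alpha\in I^{n,j}$ and $k\in\Z$
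\begin{align}
q_n(S^{N(\alpha)}x_A)&=q_n(z_n)\quad\text{if }\alpha\in A,\tag{T1}\\
V_n(S^{N(\alpha)+k}x_A)&\leq\max\bigl\{\tau_n\Omega(\alpha,k),\ \mathbf 1_A(\alpha)\varphi_n(k)\bigr\},\tag{T2}\\
p_j(S^{N(\alpha)+k}x_A)&\leq4\max\bigl\{B_n^d\tau_n\Omega(\alpha,k),\ P_A(\alpha,k)\bigr\}.\tag{T3}
\end{align}
\end{defn}

One should think of $x_A$ as a sum of copies of $z_n$ placed at the positions $N(\alpha)$, $\alpha\in A$, plus small corrections. Taking $\alpha=0$ and $k=0$ in (T3) we get
\begin{equation}\label{eq:En}
p_j(x_A)\leq E_n .
\end{equation}
Note also that $p_{n-1}$ admits tests of type $n$. Indeed, the only set to be considered is $A=\{0\}$, and $x_A=z_n$ works.

\begin{lem}\label{l:division}
Suppose that $p_j$ admits tests of type $n$. Then every $q\in\cL$ with $\|q-q_n\|_j\leq1/8$ divides $v_n$ with constants $(C_n,\eta_n)$ for $p_j$.
\end{lem}

\begin{proof}
We check the hypothesis of Lemma \ref{l:HB} for $p_j$, $v_n$, $\eta_n$ and $\delta_n$. Let $r$ satisfy \eqref{eq:r}. By (d), $\sum_h|r(h)|w_j(h)\geq2/\Lambda_n$. The terms with $w_j(h)>\Lambda_n$ contribute at most $1/\Lambda_n$ to this sum, so
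\begin{equation}\label{eq:mass}
\sum_{w_j(h)\leq\Lambda_n}|r(h)|\geq\Lambda_n^{-2}.
\end{equation}
For each $h\in\Z$ select one pair $(\alpha,k)$ attaining the minimum in \eqref{eq:wj}, and put $\tilde r(\alpha,k)=r(h)$. Let $\tilde r$ vanish at the pairs not selected. Then $\sum|\tilde r|\,\Omega\leq1$. If $w_j(h)\leq\Lambda_n$, the selected $\alpha$ has $\rho(\alpha)\leq\Lambda_n$. Since $W_i\geq2$ for all $i$ and $W_i>\Lambda_n$ for $i\geq n$, this forces $\alpha\in I^{n,j}_{\leq D_n}$. By \eqref{eq:mass}, $\tilde r$ satisfies the assumptions of Proposition \ref{p:graded} with the parameters of (e).

Define
$$
g_A(\alpha,k)=q(S^{N(\alpha)+k}x_A)/q_n(z_n).
$$
As $\|q\|_j\leq Q_n$, the bounds on $|g_A(\alpha,k)|$ required in Proposition \ref{p:graded} follow from (T3), (b) and the choice of $\tau_n$. If $\alpha\in A$, then $\Omega(\alpha,0)\leq W_n^{2D_n}$ and $\varphi_n(0)\leq1$, so (T3) gives $p_j(S^{N(\alpha)}x_A)\leq4$. Together with (T1), this yields
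$$
|g_A(\alpha,0)-1|\leq4\|q-q_n\|_j\leq1/2 .
$$
Hence there are $A$ and $|l|\leq L$ with $|\sum_hr(h)q(S^{h+l}x_A)|\geq\kappa$. By \eqref{eq:shift} and \eqref{eq:En}, the sequence $y=S^lx_A/(E_n\omega(l))$ belongs to $K_j\cap c_{00}$, and $|\sum_hr(h)q(S^hy)|\geq\delta_n$.
\end{proof}

The next lemma closes the induction. The tests of type $n$ will be corrected so as to satisfy the relations of type greater than $n$ very accurately. No correction is made for the other relations.

\begin{lem}\label{l:step}
Suppose that $p_{j-1}$ and $\Xi_{j-1}$ have been constructed, and that $p_{j-1}$ admits tests of every type $n<j$. Then $c$ and $t$ in \eqref{eq:step} can be chosen so that $\sum_\nu|c_\nu|\leq C_{n(j)}$, $t\geq j$, the gauge $p_j$ admits tests of every type $n\leq j$, and there are $k_j$ and $\Xi_j$ as in \eqref{eq:Xi}.
\end{lem}

\begin{proof}
Write $p=p_{j-1}$, $w=w_{j-1}$ and $s=n(j)$. As noted above, $p$ also admits tests of type $j$. Fix test sequences of all types $n\leq j$ for $p$. By Lemma \ref{l:basic}(2), there is $k_j$ outside the supports of the elements of $\Xi_{j-1}$ such that
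$$
\Xi=\Xi_{j-1}\cup\bigl(\Xi_{j-1}+\mathbf 1_{\{k_j\}}\bigr)\subset K_{j-1}.
$$
Let $F$ be the finite set formed by $\Xi$ and the test sequences of types $n<s$. By Lemma \ref{l:division}, $q$ divides $v_s$ with constants $(C_s,\eta_s)$ for $p$. Let $M=M_j$ and $c\in\C^M$ be those corresponding to $F$. We will apply Lemma \ref{l:glue} finitely many times, so that every sufficiently large $t$ will do.

For $x\in F$, take $y_1,\dots,y_M$ as in \eqref{eq:divides}. The \emph{correcting family} of $x$ is defined by $x_0=x$, $x_{e_\nu}=y_\nu$, and $x_\gamma=0$ for $|\gamma|\geq2$. For this family, $R_0$ is controlled by \eqref{eq:divides}, $R_{e_\nu}(k)=2|v_s(S^ky_\nu)|$, and the other $R_\beta$ vanish. Since $\|v_s\|_{j-1}\leq1$, we obtain for all $k,h,\beta$ and all $\gamma\neq0$
\begin{equation}\label{eq:correct}
\frac{R_\beta(k+h)}{w(h)^2}\leq2\eta_s\,p(x)\,w(k)^2,\qquad p(S^kx_\gamma)\leq\eta_s\,p(x)\,w(k)^2 .
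\end{equation}
Let $\Xi_j$ consist of the sequences $x^t$ obtained from the correcting families of the elements of $\Xi$. As $2\eta_s\leq1$, Lemma \ref{l:glue}(3) with $\varepsilon=1$ and $(\gamma,k)=(0,0)$ gives $\Xi_j\subset K_j$, and Lemma \ref{l:glue}(1) gives \eqref{eq:Xi}.

Now fix $n\leq j$, $d\leq D_n$ and a non-empty $A\subset I_d^{n,j}$. Abbreviate $I=I^{n,j}$ and $I'=I^{n,j-1}$, so that $I=I'\times\N_0^M$, and put
$$
A_\gamma=\{\alpha\in I':(\alpha,\gamma)\in A\}.
$$
If $A_\gamma\neq\emptyset$, then $A_\gamma\subset I'_{d-|\gamma|}$. If $s\geq n$, this happens only for $\gamma=0$. We will take $x_A=x^t$ for a suitable family $(x_\gamma)$. Given $(\alpha,\gamma)\in I$ and $k\in\Z$, we write $a=N(\alpha)+k$ and use Lemma \ref{l:glue} at the point $(\gamma,a)$, with $\varepsilon=\tau_n$. Its error term is admissible in (T2) and (T3), since by \eqref{eq:wj}
$$
\tau_nW_s^{2|\gamma|}w(a)^2\leq\tau_n\Omega((\alpha,\gamma),k).
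$$

\emph{Case 1: $s>n$.} Let $(x_\gamma)$ be the correcting family of $x=x_{A_0}\in F$. By \eqref{eq:En} and (c), $2\eta_s\,p(x)\leq\tau_n$. Using \eqref{eq:correct} and $\|V_n\|_{j-1}\leq1$, parts (2) and (3) of Lemma \ref{l:glue} give
\begin{align*}
V_n(S^{N(\alpha,\gamma)+k}x_A)&\leq\max\bigl\{\tau_n\Omega((\alpha,\gamma),k),\ \mathbf 1_{\{0\}}(\gamma)\,V_n(S^ax)\bigr\},\\
p_j(S^{N(\alpha,\gamma)+k}x_A)&\leq\max\bigl\{\tau_n\Omega((\alpha,\gamma),k),\ \mathbf 1_{\{0\}}(\gamma)\,p(S^ax)\bigr\}.
\end{align*}
So $x_A$ inherits (T2) and (T3) from $x$. It inherits (T1) by Lemma \ref{l:glue}(1).

\emph{Case 2: $s\leq n$.} Put $x_\gamma=x_{A_\gamma}$ if $A_\gamma\neq\emptyset$, and $x_\gamma=0$ otherwise. Then (T1) and (T2) follow directly from parts (1) and (2) of Lemma \ref{l:glue}. To prove (T3), observe that
$$
\frac{R_\beta(a+h)}{w(h)^2}\leq\max\Bigl\{\frac{4V_n(S^{a+h}x_\beta)}{w(h)^2},\ B_n\max_\nu p(S^ax_{\beta+e_\nu})\Bigr\}.
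$$
Indeed, $|v_s|\leq V_n$. If $s<n$ we use \eqref{eq:shift} and $4\|q\|_{j-1}\sum_\nu|c_\nu|\leq4Q_sC_s\leq B_n$, while if $s=n$ all the $x_{\beta+e_\nu}$ are zero.

Put $G_\beta=0$ if $A_\beta=\emptyset$, and otherwise
$$
G_\beta=4\max\bigl\{B_n^{d-|\beta|}\tau_n\Omega(\alpha,k),\ P_{A_\beta}(\alpha,k)\bigr\}.
$$
By (T3) for $p$, we have $p(S^ax_\beta)\leq G_\beta$. We claim that also $4V_n(S^{a+h}x_\beta)/w(h)^2\leq G_\beta$ for every $h$. Assume $A_\beta\neq\emptyset$, and write $h=N(\alpha')+k'$ with $\alpha'\in I'$ and $w(h)^2=\Omega(\alpha',k')$. Since $\varphi_n(k+k')\leq w_{n-1}(k')^2\varphi_n(k)$, (T2) gives
$$
\frac{V_n(S^{a+h}x_\beta)}{w(h)^2}\leq\max\bigl\{\tau_n\Omega(\alpha,k),\ \mathbf 1_{A_\beta}(\alpha+\alpha')\varphi_n(k)\bigr\}.
$$
If $\alpha+\alpha'\in A_\beta$, then either $\alpha\in A_\beta$ or $\alpha\in I'_{<d-|\beta|}$. In both cases $\varphi_n(k)\leq P_{A_\beta}(\alpha,k)$, which proves the claim.

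By Lemma \ref{l:glue}(3), it only remains to see that $G_\gamma$, and the numbers $B_nG_\beta$ with $\beta\geq\gamma$, $\beta\neq\gamma$, are bounded by
$$
G=4\max\bigl\{B_n^d\tau_n\Omega((\alpha,\gamma),k),\ P_A((\alpha,\gamma),k)\bigr\}.
$$
Suppose that $A_\gamma\neq\emptyset$. Then $\alpha\in A_\gamma$ means $(\alpha,\gamma)\in A$, and $\alpha\in I'_{<d-|\gamma|}$ implies $(\alpha,\gamma)\in I_{<d}$. Hence $G_\gamma\leq G$. Suppose next that $\beta\geq\gamma$, $\beta\neq\gamma$ and $A_\beta\neq\emptyset$. Then $|\beta|>|\gamma|$, so $s<n$ and $B_nB_n^{d-|\beta|}\leq B_n^d$. If $P_{A_\beta}(\alpha,k)\neq0$, then $\alpha\in I'_{\leq d-|\beta|}$, so $(\alpha,\gamma)\in I_{<d}$ and
$$
B_nP_{A_\beta}(\alpha,k)\leq B_n^d\Phi_n=P_A((\alpha,\gamma),k).
$$
Thus $B_nG_\beta\leq G$, and (T3) holds.
\end{proof}

\begin{thm}\label{t:main}
For every quasianalytic weight $\omega$ there exist a complex AM-space $X$, linearly isomorphic to $C[0,1]$, and a lattice automorphism $T:X\to X$ such that $\|T^k\|\leq\omega(k)$ for all $k\in\Z$, and $T^m$ is transitive for every integer $m\neq0$.
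\end{thm}

\begin{proof}
Let $(p_j)$ be the gauges obtained from Lemma \ref{l:step}, and let $K=\bigcap_jK_j$. As the compact sets $K_j$ decrease,
$$
\|f\|:=\sup_{x\in K}|f(x)|=\lim_j\|f\|_j=\inf_j\|f\|_j,\qquad f\in\cL .
$$
Let $X$ be the closure in $C(K)$ of the restrictions of the functions in $\cL$. This is a complex AM-space in which $\mathcal D$ is dense. By \eqref{eq:shift}, and since the weights $w_j$ decrease, $T$ induces a lattice automorphism of $X$ with
\begin{equation}\label{eq:powers}
\|T^k\|\leq w_j(k)^2\leq\omega(k),\qquad k\in\Z,\ j\geq0 .
\end{equation}

By \eqref{eq:Xi} and compactness, every element of $\{0,1\}^\N$ has the form $(\xi(k_i))_i$ for some $\xi\in K$ with $\xi(0)=1$. The functions $x\mapsto|x(0)|\wedge|x(k_i)|$ have norm at most one, so the evaluations at these points give an uncountable $1$-separated subset of $X^*$. Every separable AM-space is isomorphic to the space of continuous functions on a compact metric space \cite{Benyamini}. Here the latter must be uncountable, so $X$ is isomorphic to $C[0,1]$ by Milutin's theorem \cite[Section 4.4]{AK}.

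Suppose now that $Y$ is a non-trivial closed subspace of $X$ which is invariant under $T^m$. Take $f\in Y$ with $\|f\|=2$. By Riesz's lemma and the density of $\mathcal D$, there are $q',v\in\mathcal D$ with
$$
\|q'-f\|<\tfrac1{16},\qquad\|v\|<1,\qquad\operatorname{dist}(v,Y)>\tfrac34 .
$$
For all large $j$ we have $\|q'\|_j\geq1\geq\|v\|_j$, so $(q',v)=(q_n,v_n)$ for some $n$. Having fixed $n$, choose $q\in\mathcal D$ with
$$
\|q-f\|<\min\Bigl\{\frac1{16},\frac1{4C_nW_n^2}\Bigr\}.
$$
Then $\|q-q_n\|<1/8$. Hence there is $j$ with $(n(j),f_j,m_j)=(n,q,m)$ and $\|q-q_n\|_{j-1}\leq1/8$. Let $U=\sum_\nu c_\nu T^{N_\nu}$ be formed with the coefficients and exponents of step $j$. It is a polynomial in $T^m$, so $Uf\in Y$. By \eqref{eq:relation} and \eqref{eq:powers}, $\|U\|\leq C_nW_n^2$ and $\|Uq-v\|\leq1/2$. Therefore
$$
\operatorname{dist}(v,Y)\leq\|Uq-v\|+\|U\|\,\|f-q\|<\tfrac34,
$$
a contradiction.
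\end{proof}

\begin{cor}
For every $\varepsilon>0$, and over either scalar field, there is a transitive lattice automorphism $T$ of a separable infinite-dimensional AM-space with $\|T\|\leq1+\varepsilon$ and $\|T^{-1}\|\leq1+\varepsilon$.
\end{cor}

\begin{proof}
Apply Theorem \ref{t:main} with $\omega(k)=(1+\varepsilon)^{|k|}$. The restriction of $T$ to the real part of $X$ is also transitive, since $Y\oplus iY$ is a closed invariant subspace whenever $Y$ is.
\end{proof}

\begin{rem}
By Krein's theorem, no positive operator on $C[0,1]$ with its usual order is transitive. Theorem \ref{t:main} shows that this fails, even for lattice automorphisms, once the same Banach space is given a suitable equivalent AM-space structure without unit.
\end{rem}

\section{Spectrum and growth of the powers}\label{s:spectrum}

We use two classical facts about a lattice automorphism $T$ of a complex Banach lattice. Its spectrum $\sigma(T)$ is cyclic, so that it contains all the powers of each of its unimodular elements \cite[Theorem V.4.4]{Schaefer}. Moreover, if $\sigma(T)=\{1\}$, then $T$ is the identity \cite{SWA}. A closed cyclic proper subset of the unit circle $\mathbb T$ consists of finitely many roots of unity. Hence, as observed in \cite[Section 2]{GK},
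\begin{equation}\label{eq:dichotomy}
\sigma(T)\subsetneq\mathbb T\quad\Longrightarrow\quad T^m=\mathrm{Id}\ \text{ for some }m\in\N .
\end{equation}

\begin{prop}\label{p:spectrum}
The operator constructed in Theorem \ref{t:main} satisfies $\sigma(T)=\mathbb T$.
\end{prop}

\begin{proof}
Consider the steps with $n(j)=1$ and $m_j=\pm1$, and recall that $t\geq j$ at step $j$. By \eqref{eq:relation} and \eqref{eq:powers}, $\|T^k\|\leq W_1^2$ for infinitely many positive and infinitely many negative $k$. So $T$ and $T^{-1}$ have spectral radius at most $1$, that is, $\sigma(T)\subset\mathbb T$. No $T^m$ with $m\in\N$ is the identity, so \eqref{eq:dichotomy} gives equality.
\end{proof}

Wermer's theorem states that an invertible operator on a complex Banach space which satisfies \eqref{eq:wermer}, and whose spectrum has more than one point, is not transitive (\cite{Wermer}; see \cite[Chapter 5]{CF} for this form). By Theorem \ref{t:main} and Proposition \ref{p:spectrum}, condition \eqref{eq:wermer} cannot be replaced there by the bound $\|T^k\|\leq\omega(k)$ for any quasianalytic weight $\omega$. For lattice automorphisms we obtain a characterization with no spectral hypothesis.

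\begin{cor}\label{c:sharp}
For a weight $\omega$, the following are equivalent:
\begin{enumerate}
\item Every lattice automorphism $T$ of a complex Banach lattice of dimension greater than one, with $\|T^k\|\leq\omega(k)$ for all $k\in\Z$, has a non-trivial closed invariant subspace.
\item $\displaystyle\sum_{k\in\Z}\frac{\log\omega(k)}{1+k^2}<\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{t:main} shows that (1) implies (2). Assume (2), and let $T$ be as in (1). Then \eqref{eq:wermer} holds, which forces $T$ and $T^{-1}$ to have spectral radius at most $1$. If $\sigma(T)=\mathbb T$, Wermer's theorem applies. Otherwise $T$ has an eigenvector, by \eqref{eq:dichotomy}.
\end{proof}

\begin{rem}
The construction relies on the norm being a supremum of point evaluations, so that the test sequences of different types do not interfere with each other. It does not decide whether a transitive lattice homomorphism can exist on an order continuous Banach lattice, and in particular on $L_p[0,1]$ for $1\leq p<\infty$.
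\end{rem}

\end{document}
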